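\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CR}{\mathcal{CR}}
\newcommand{\clJ}{\mathcal{J}}
\newcommand{\clR}{\mathcal{R}}
\newcommand{\clW}{\mathcal{W}}
\newcommand{\delbar}{\bar\partial}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\sgn}{sgn}
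\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Taubes' Gromov invariant in all homology classes]{Elementary curves and an extension of Taubes' Gromov invariant to all homology classes of Calabi--Yau $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an invariant integer-valued count of embedded pseudo-holomorphic curves in symplectic Calabi--Yau $3$-folds, for every homology class and every genus. Bai and Swaminathan had constructed such a count for twice a primitive class. Our correction terms are themselves signed counts of embedded curves, and below any area bound they vanish for a $C^0$-dense set of almost complex structures. The invariant equals that of Ionel and Parker, so it determines the Gopakumar--Vafa invariants. We also settle the conjecture of Bai and Swaminathan about their count: it holds in genus at most $3$, it fails in genus $4$, and an explicit correction of it holds in all genera.
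\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a symplectic Calabi--Yau $3$-fold, that is, a closed symplectic $6$-manifold with vanishing first Chern class. Its Gromov--Witten invariants $\GW_{A,h}(X)$ count stable maps and are in general only rational. One would like to replace them by integers that count embedded curves, as Taubes \cite{Tau96} did in dimension $4$.

When $A$ is primitive, the signed number of embedded curves of class $A$ and genus $h$ is already an invariant \cite{Zin11,DW23}. In other classes this number jumps when curves collapse onto multiple covers. Bai and Swaminathan \cite{BS24} analysed the collapse onto double covers, and found correction terms which restore invariance when $A$ is twice a primitive class. In this paper we construct correction terms for all classes.

\subsection{Statement of the main Theorem}

A \emph{$J$-curve} is the image of a simple $J$-holomorphic map with closed connected domain. Let $\Sigma$ be a closed oriented surface of genus $g$, and let $N\to\Sigma$ be a complex vector bundle of rank $2$ and degree $2g-2$. We write $\CR(N)$ for the space of pairs $(j,D)$, where $j$ is a complex structure on $\Sigma$ and $D$ is an $\bR$-linear Cauchy--Riemann operator on $N$. We usually omit $j$.

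These operators have index $0$. An invertible one has a sign $\sgn(D)=\pm1$, given by the parity of the number of non-invertible operators on a generic path to an invertible $\bC$-linear operator. An embedded $J$-curve $C\subset X$ has a normal deformation operator $D_C\in\CR(N_C)$, and we put $\sgn(C)=\sgn(D_C)$.

\begin{Definition}[Rigidity]
An operator $D$ is \emph{$m$-rigid} if the nonzero elements of $\ker D$ have no zeros and $\ker\varphi^*D=\varphi^*\ker D$ for every holomorphic branched cover $\varphi:\Sigma'\to\Sigma$ of degree at most $m$ with $\Sigma'$ smooth and connected. The set of such operators is denoted by $\clR_m(N)$. We call $D$ \emph{super-rigid} if it is invertible and $m$-rigid for all $m$. We call $J$ \emph{super-rigid} if all $J$-curves are embedded, pairwise disjoint and have super-rigid normal operators.
\end{Definition}

Generic $J$ are super-rigid by a theorem of Wendl \cite{Wen23}. Note that an $m$-rigid operator need not be invertible.

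Our weights are normalized at the following operators, which go back to \cite{Lee04,LP07,IP18}. Let $L$ be a holomorphic square root of the canonical bundle $K$ of $(\Sigma,j)$. Choose an area form $\vol$, and a Hermitian metric on $L$ with real part $(\cdot,\cdot)$. Put $D_L=\delbar+P$, where $P:L\to\Lambda^{0,1}T^*\Sigma\otimes L$ is determined by $2\re(Pv\cdot w)=(v,w)\,\vol$.

\begin{Definition}[Elementary operators]
An operator is \emph{$m$-elementary} if it is invertible and can be joined within $\clR_m(N)$ to an operator isomorphic to some $D_L\oplus D_L$.
\end{Definition}

An operator $D$ defines an almost complex structure $J_D$ on the total space of $N$. On the closed unit disc bundle it is tamed by a symplectic form for which the zero section has area $1$ (see \S\ref{sec:fibred}). From now on, $M$ denotes either $X$ or such a disc bundle. We write $\clJ(M)$ for the space of compatible almost complex structures in the first case, and of tame ones in the second.

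\begin{Definition}[Elementary almost complex structures]
For $\Lambda>0$, let $\clJ^\Lambda(M)$ be the set of $J\in\clJ(M)$ such that no $J$-curve in $M$ of area at most $\Lambda$ meets $\partial M$. Put $m(C)=\lfloor\Lambda/\omega(C)\rfloor$. We call $J\in\clJ^\Lambda(M)$ \emph{$\Lambda$-rigid} if the $J$-curves $C$ of area at most $\Lambda$ are embedded and pairwise disjoint, and each $D_C$ is invertible and $m(C)$-rigid. We call $J$ \emph{$\Lambda$-elementary} if moreover each $D_C$ is $m(C)$-elementary.
\end{Definition}

A $\Lambda$-rigid $J$ has finitely many curves of area at most $\Lambda$. The symbol $\sum_{C:\,A,h}$ will denote the sum over $J$-curves of class $A$ and genus $h$.

\begin{Definition}[Weights]\label{def:weights}
Let $D\in\clR_d(N)$ be invertible and let $M$ be the disc bundle. A \emph{$d$-filling} of $D$ is a $d$-elementary $J$ in the path component of $J_D$ in $\clJ^d(M)$. Using the curves of any $d$-filling, define
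\[
\w_{d,h}(D)=\sgn(D)\sum_{S:\,d[\Sigma],h}\sgn(S)\ \in\bZ .
\]
\end{Definition}

We will show that fillings exist and that $\w_{d,h}(D)$ depends only on $D$. To state the result we need the series
\[
G_g(q,t)=\log\Bigl(1+\sum_{d\ge1}\ \sum_{\mu\vdash d}\ \prod_{\square\in\mu}\Bigl(2\sin\frac{\mathrm{hook}(\square)\,t}{2}\Bigr)^{2g-2}q^d\Bigr).
\]
Ionel and Parker \cite{IP18} define invariants $e_{A,h}(X)$ by
\begin{equation}\label{eq:IP}
\sum_{A\neq0,\,h}\GW_{A,h}(X)\,t^{2h-2}q^A=\sum_{A\ne0,\,h}e_{A,h}(X)\,G_h(q^A,t).
\end{equation}

\begin{Theorem}\label{thm:main}
Let $A$ be any class with $\omega(A)>0$, and let $h\ge0$. For a super-rigid $J\in\clJ(X)$, define the integer
\begin{equation}\label{eq:Gr}
\Gr_{A,h}(X,\omega,J)=\sum_{C:\,A,h}\sgn(C)+\sum_{\substack{dB=A\\ d\ge2}}\ \sum_{g\le h}\ \sum_{C:\,B,g}\sgn(C)\,\w_{d,h}(D_C).
\end{equation}
\begin{enumerate}[\normalfont(i)]
\item This integer does not depend on $J$. The resulting invariant $\Gr_{A,h}(X,\omega)$ equals $e_{A,h}(X)$, and for fixed $A$ it vanishes for all but finitely many $h$.
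\item For every $\Lambda$, the $\Lambda$-elementary structures are $C^0$-dense in $\clJ(X)$. If $J$ is $\Lambda$-elementary and $\omega(A)\le\Lambda$, then no correction is needed:
\[
\Gr_{A,h}(X,\omega)=\sum_{C:\,A,h}\sgn(C).
\]
\end{enumerate}
\end{Theorem}

The Calabi--Yau hypothesis can be weakened to $c_1(A)=0$; see Remark~\ref{rem:general}.

\subsection{Ingredients of the proof}

We do not classify the bifurcations of multiple covers. Instead we change $J$ near each curve so as to make its normal operator elementary. This creates new curves, which must be changed in turn. The process stops provided that every new curve has degree at least $2$ over the old one, because areas then double at each step.

The danger is the creation of new curves of degree $1$. They appear when the normal operator passes through a non-invertible operator. The first ingredient shows that this can always be avoided.

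\begin{Theorem}\label{thm:components}
For each fixed $j$, the invertible operators on $N$ form exactly two path components, distinguished by the sign. Both contain $m$-elementary operators for every $m$.
\end{Theorem}

The proof rests on an explicit operator with $1$-dimensional kernel which acquires no new kernel on any branched cover. The second ingredient, Proposition~\ref{prop:surgery}, realizes a path of invertible operators by a $C^0$-small change of $J$ which creates no curves of degree $1$. Together they give the following.

\begin{Theorem}\label{thm:dense}
Every $J\in\clJ^\Lambda(M)$ is a $C^0$-limit of super-rigid $\Lambda$-elementary structures.
\end{Theorem}

The third ingredient is that an elementary curve contributes $\pm G_g$ to the Gromov--Witten series. For $D_L\oplus D_L$ this is a computation of Ionel and Parker based on \cite{BP08}. We extend it to both signs using the cokernel bundles of \cite{BS24}.

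\subsection{Relations with other work}

\subsubsection{Gopakumar--Vafa invariants}
The Gopakumar--Vafa invariants $n_{A,h}$ and the numbers $e_{A,h}$ determine each other through universal integer formulas, and they agree when $A$ is primitive \cite{IP18}. Integrality of $e_{A,h}$ was proved in \cite{IP18}, and vanishing for large $h$ in \cite{DIW21}. Theorem~\ref{thm:main} gives another proof of both facts.

The idea of deforming a curve to an elementary one and inducting over the new curves is due to Ionel and Parker. They follow the Gromov--Witten contributions of clusters across birth--death walls, and obtain $e_{A,h}$ as a formal sum of such contributions. In particular, their work together with \cite{Wen23,Zin11} already shows that equation \eqref{eq:expansion} below has an integer solution. What we add is that the solution, and $e_{A,h}$ itself, are signed numbers of embedded curves of a single almost complex structure. Pardon \cite{Par23} has given a related reduction to local curves in the complex analytic setting.

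\subsubsection{Twice a primitive class}
Write $\Gr^{\BS}_{2A,h}$ for the invariant of \cite[Theorem 1.6]{BS24}. It is given by \eqref{eq:Gr} with weights $\w^{\BS}_{2,h}$ which vanish on $\bC$-linear operators. Conjecture 1.10 of that paper asserts that $\Gr^{\BS}_{2A,h}=e_{2A,h}$, and it is proved there for $h=0$. Define integers $c_{g,h}$ by
\begin{equation}\label{eq:c}
\sum_h c_{g,h}\,y^{2h-2}=y^{4g-4}\Bigl((4-2y)^{g-1}+(4+2y)^{g-1}-2(4-y^2)^{g-1}\Bigr).
\end{equation}

\begin{Theorem}\label{thm:BS}
In genus $g$ we have $\w^{\BS}_{2,h}=\w_{2,h}-c_{g,h}$. Hence, for primitive $A$,
\begin{equation}\label{eq:BS}
\Gr^{\BS}_{2A,h}(X,\omega)=e_{2A,h}(X)-\sum_{g\ge2}c_{g,h}\,n_{A,g}(X).
\end{equation}
The conjectured equality $\Gr^{\BS}_{2A,h}=e_{2A,h}$ always holds for $h\le3$. It holds for all $h$ if and only if $n_{A,g}(X)=0$ for all $g\ge2$. It fails for $h=4$ on a smooth projective Calabi--Yau $3$-fold.
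\end{Theorem}

Thus $\Gr_{A,h}-\sum_g c_{g,h}\Gr_{A/2,g}$, with the sum omitted when $A$ is not divisible by $2$, extends $\Gr^{\BS}$ to all classes. The $\bC$-linear normalization itself does not extend: in genus $3$ no invertible $\bC$-linear operator is $3$-rigid \cite{BP06}.

\subsubsection{Weighted counts of embedded curves}
Doan and Walpuski \cite{DW24} ask for integer weights, depending on the normal operator and the covering degree, which make the count of curves of all genera invariant. They construct candidates in degree $2$. For any integers $\kappa_h$, the finite sums $\sum_h\kappa_h\w_{d,h}$ are such weights in all degrees. Conversely, Corollary~\ref{cor:universal} shows that every invariant count with locally constant weights is a linear combination of the $\Gr_{A,h}$.

\subsection{Technical remarks concerning virtual classes}

Definition~\ref{def:weights} and formula \eqref{eq:Gr} involve only regular embedded curves. Our proof that they are independent of choices does use Gromov--Witten theory, unlike the proof in \cite{BS24}. We obtain a wall-crossing formula in every degree (Corollary~\ref{cor:wall}), but it is recursive, and we do not give a closed formula for the jump across an individual wall.

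\subsection{Structure of the paper}

Section~\ref{sec:review} collects the compactness statements and the results from Gromov--Witten theory that we use. Theorem~\ref{thm:components} is proved in Section~\ref{sec:operators} and Theorem~\ref{thm:dense} in Section~\ref{sec:surgery}. Section~\ref{sec:invariant} proves Theorem~\ref{thm:main}, and Section~\ref{sec:BS} proves Theorem~\ref{thm:BS}.

\subsection*{Conventions}
Homology classes lie in $H_2$ modulo torsion. Area means $\omega$-area. Dimensions are real. We put $y=2\sin(t/2)$.

\section{Review of embedded curves and super-rigidity}\label{sec:review}

\subsection{Almost complex structures on normal bundles}\label{sec:fibred}

Fix $(j,D)\in\CR(N)$ and a Hermitian metric on $N$. Let $a:N\to\Lambda^{0,1}T^*\Sigma\otimes N$ be a smooth fibre-preserving map, not necessarily linear. In a local holomorphic coordinate $z$ and a trivialization of $N$, write $Dv+a(v)=\delbar v+\alpha(z,v)\,d\bar z$. Let $J_{D,a}$ be the almost complex structure on $N$ whose $(1,0)$-forms are spanned by $dz$ and $dv+\alpha\,d\bar z$, and put $J_D=J_{D,0}$. Then $J_{D,a}-J_D$ is the map $2ia:T\Sigma\to N$, viewed as an endomorphism of $TN$. If $a$ is linear, then $J_{D,a}=J_{D+a}$.

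The projection to $\Sigma$ is $J_{D,a}$-holomorphic and its fibres are copies of $\bC^2$. So every $J_{D,a}$-curve has positive degree, and the curves of degree $1$ are the graphs of solutions of $Ds+a(s)=0$. The $J_D$-curves are the images of elements of $\ker\varphi^*D$ for branched covers $\varphi$. In particular, if $D$ is $m$-rigid, then the $J_D$-curves of degree at most $m$ are the graphs of elements of $\ker D$, and these are pairwise disjoint.

Thurston's construction gives a symplectic form on $\bP(N\oplus\bC)$ which tames $J_{D,a}$ on any given compact subset of $N$; compare \cite[Lemma 3.6]{DW21}. We always use forms of this kind, so that $M$ lies in a closed symplectic manifold.

Let $C$ be an embedded $J$-curve. Identify a tubular neighbourhood of $C$ with a neighbourhood of the zero section in $N_C$, and put $\Phi_\delta(x,v)=(x,\delta v)$. Split $TN_C=TC\oplus N_C$ by a connection. Pulling back an endomorphism by $\Phi_\delta$ multiplies its block $TC\to N_C$ by $\delta^{-1}$, its block $N_C\to TC$ by $\delta$, and its diagonal blocks by $1$. It follows that
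\begin{equation}\label{eq:rescale}
\Phi_\delta^*J=J_{D_C}+O(\delta)
\end{equation}
uniformly on bounded sets \cite[\S3]{DW21}.

\subsection{Compactness and rescaling}

\begin{Lemma}[Compactness]\label{lem:compact}
Let $Z$ be a compact subset of a symplectic manifold. Let $J_n$ be smooth almost complex structures which converge in $C^0$ on $Z$ to a smooth tame $J$, and let $S_n\subset Z$ be $J_n$-curves of bounded area. Then a subsequence converges as currents to a finite sum $\sum m_iC_i$ of $J$-curves with $m_i\ge1$. It also converges in the Hausdorff distance to $\bigcup C_i$, which is therefore connected.
\end{Lemma}

\begin{proof}
For $C^\infty$ convergence this is \cite[Proposition 1.9]{DW21}. We check that $C^0$ convergence suffices. Use the Hermitian metric defined by $\omega$ and $J$, and let $\theta$ be its Hermitian form. On the tangent planes of $S_n$, both $\theta$ and $\omega$ are $1+o(1)$ times the area form. By the Federer--Fleming theorem, a subsequence converges to a closed integral current $T$ with
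\[
\mathbf M(T)\le\liminf\mathbf M(S_n)=T(\theta).
\]
So $T$ is semicalibrated by $\theta$. Such a current is a finite sum of $J$-curves by the regularity theory of De Lellis, Spadaro and Spolaor; see \cite[\S\S4--5]{DW21}.

Every point in the support of $T$ is a limit of points of $S_n$. Conversely, the monotonicity lemma \cite{Sik94} shows that $S_n$ has area at least $cr^2$ in any small ball of radius $r$ centred on $S_n$. Its proof uses only a local primitive of $\omega$ and a lower bound for $\omega$ on the tangent planes, so $c$ is independent of $n$. Testing against cut-offs of $\omega$ shows that every limit of points of $S_n$ lies in the support of $T$.
\end{proof}

It follows that $\clJ^\Lambda(M)$ is open in the $C^0$ topology, and so are its path components. The next two lemmas are forms of a standard rescaling argument; see \cite{Zin11}, \cite[Appendix B]{Wen23} and \cite{DW21}.

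\begin{Lemma}[Rescaling]\label{lem:rescale}
Let $S_n$ be $J_n$-curves of degree $d$ in a tubular neighbourhood of $C$, and suppose that $0<\delta_n=\max_{S_n}|v|\to0$. If $\Phi_{\delta_n}^*J_n$ converges uniformly on $\{|v|\le2\}$ to some $J_{D,a}$, then there is a $J_{D,a}$-curve of degree at most $d$ other than the zero section.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem:compact} to the curves $\Phi_{\delta_n}^{-1}(S_n)$, using a form which tames $J_{D,a}$. The limit has total degree $d$ and meets $\{|v|=1\}$.
\end{proof}

\begin{Lemma}[Stability]\label{lem:stable}
Let $C$ be an embedded $J$-curve with $D_C$ invertible and $m$-rigid. Let $J_n\to J$ in $C^\infty$, and let $C_n\to C$ be the $J_n$-curves given by the implicit function theorem. If $J_n$-curves $S_n$ converge to $dC$ with $d\le m$, then $S_n=C_n$ for large $n$.
\end{Lemma}

\begin{proof}
After pulling back by diffeomorphisms converging to the identity, we may assume that $C_n=C$. The estimate \eqref{eq:rescale} for $J_n$ is then uniform in $n$, so $\Phi_{\delta_n}^*J_n\to J_{D_C}$ whenever $\delta_n\to0$. If $S_n\ne C$ infinitely often, Lemma~\ref{lem:rescale} contradicts the hypothesis on $D_C$.
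\end{proof}

Lemmas~\ref{lem:compact} and~\ref{lem:stable} with $J_n=J$ show that a $\Lambda$-rigid $J$ has finitely many curves of area at most $\Lambda$, as in \cite[Theorem 1.6]{DW21}.

\begin{Lemma}[Openness]\label{lem:open}
The set $\clR_m(N)$ is open in $\CR(N)$. Hence so is the set of $m$-elementary operators.
\end{Lemma}

\begin{proof}
Let $D_n\to D\in\clR_m(N)$. Normalized elements of $\ker D_n$ subconverge uniformly to nonzero elements of $\ker D$, so they have no zeros for large $n$. It remains to exclude a sequence of $J_{D_n}$-curves $S_n$ of a fixed degree $d$ with $2\le d\le m$.

The \emph{trace} of $S_n$ is the section obtained by adding up the points of $S_n$ in each fibre, with multiplicity. It is continuous and is killed by $D_n$ away from finitely many points, so it lies in $\ker D_n$. Translations by $\ker D_n$ and dilations preserve $J_{D_n}$. We may therefore assume that $S_n$ has trace zero and that $\max_{S_n}|v|=1$.

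By Lemma~\ref{lem:compact}, a subsequence converges to a connected union of graphs of elements of $\ker D$. These graphs are disjoint, so the limit is $d$ times the graph of a single section $s$, and $\max|s|=1$. Having trace zero means that $\int_{S_n}\eta(v)=0$ for all $\eta\in\Omega^2(\Sigma,N^*)$. This condition passes to the limit and gives $s=0$, a contradiction.
\end{proof}

\subsection{Local contributions}

We now state the results that we take from the literature.

\begin{enumerate}[(F1)]
\item Super-rigid structures are $C^\infty$-dense in $\clJ(M)$ \cite[Theorem A and the discussion after it]{Wen23}.

\item For $J\in\clJ^\Lambda(M)$, the stable maps into $M$ of area at most $\Lambda$ form open and closed subsets of the moduli spaces of the ambient closed manifold. Their virtual counts \cite{Par16} define a series $\GW(M,J)$ modulo classes of area greater than $\Lambda$. This series is constant on the path components of $\clJ^\Lambda(M)$ \cite[\S2]{IP18}.

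\item Suppose that $\ker\varphi^*D=\varphi^*\ker D$ for every stable map $\varphi\in\overline{\mathcal M}_h(\Sigma,d)$. Then the spaces $\coker\varphi^*D/\varphi^*\coker D$ form an orbibundle over $\overline{\mathcal M}_h(\Sigma,d)$, oriented by $\det(\varphi^*D)\otimes\det(D)^*$. For fixed $j$ it varies continuously with $D$ \cite[\S6.1 and Appendix B]{BS24}. (The construction is stated there for $d\ge2$, and is the same for $d=1$.) We write $\nu_{d,h}(D)$ for its virtual Euler number, and put
\[
E(D;q,t)=\sum_{d,h}\nu_{d,h}(D)\,q^dt^{2h-2}.
\]

\item If $J$ is $\Lambda$-rigid, then by \cite[Theorem 1.2]{Zin11},
\[
\GW(M,J)\equiv\sum_{\omega(C)\le\Lambda}\sgn(C)\,E(D_C;q^{[C]},t).
\]
Here and below, $\equiv$ denotes equality modulo classes of area greater than $\Lambda$.

\item If $D$ is super-rigid and has the form $D'\oplus D'$, then $\sgn(D)=1$ and $E(D;q,t)=G_g(q,t)$ \cite[\S3]{IP18}.
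\end{enumerate}

The hypothesis of (F3) holds for every $D\in\clR_d(N)$. Indeed, an element of $\ker\varphi^*D$ defines a $J_D$-holomorphic map whose image is a connected union of graphs, hence a single graph. So $E(D;q,t)$ is defined modulo $q^{m+1}$ for $D\in\clR_m(N)$.

\begin{Lemma}\label{lem:nu}
The function $\nu_{d,h}$ is locally constant on $\clR_d(N)$.
\end{Lemma}

\begin{proof}
On the invertible part of $\clR_d(N)$, this follows by applying (F2) and (F4) to the structures $J_D$ on the disc bundle. Now let $(j_0,D_0)\in\clR_d(N)$ be arbitrary. Trivialize $\CR(N)$ locally over the space of complex structures, and choose a neighbourhood $V\times V'\subset\clR_d(N)$ of $(j_0,D_0)$ with $V'$ convex. Invertible operators are dense for fixed $j$. After shrinking $V$, we may thus assume that $V$ is connected and that $V\times\{D_1\}$ consists of invertible operators for some $D_1\in V'$. Then $\nu_{d,h}$ is constant on $V\times\{D_1\}$, and it is constant on each $\{j\}\times V'$ by (F3).
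\end{proof}

\section{Elementary operators}\label{sec:operators}

Throughout this section $j$ is fixed, unless we say otherwise. Since complex bundles on $\Sigma$ are classified by rank and degree, we may take $N=L\oplus L$.

\subsection{Definite operators}

Define $\beta:N\times N\to K$ by $\beta(v,w)=v_1w_1+v_2w_2$. The formula $\langle\eta,w\rangle=2\re\beta(\eta,w)$ gives a perfect real pairing of $\Lambda^{0,1}T^*\Sigma\otimes N$ with $N$, with values in real $2$-forms. Hence
\[
\langle(D-\delbar)v,w\rangle=b_D(v,w)\,\vol
\]
defines an affine bijection $D\mapsto b_D$ between operators and fields of real bilinear forms on $N$. As $\beta(s,s)$ is a $(1,0)$-form and $\beta$ is holomorphic, every section $s$ satisfies
\begin{equation}\label{eq:stokes}
d\re\beta(s,s)=\langle\delbar s,s\rangle=\langle Ds,s\rangle-b_D(s,s)\,\vol .
\end{equation}
For a branched cover $\varphi:\Sigma'\to\Sigma$, the same identity holds for sections of $\varphi^*N$, where we use the natural map $\varphi^*K\to K_{\Sigma'}$. By Stokes' theorem,
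\begin{equation}\label{eq:vanish}
\int_{\Sigma'}b_D(s,s)\,\varphi^*\vol=0\qquad\text{for all }s\in\ker\varphi^*D.
\end{equation}

Call $D$ \emph{definite} if $b_D(v,v)>0$ for all $v\ne0$. Definite operators form a convex set which contains $D_L\oplus D_L$. They are super-rigid by \eqref{eq:vanish}. This is essentially the vanishing argument of Lee and Parker \cite{LP07}. The same argument applies on the boundary of the convex set, where it yields the following operator.

\begin{Proposition}[A rigid operator with kernel]\label{prop:star}
There are an operator $D_*$ and a nowhere vanishing section $\sigma$ of $N$ such that $\ker\varphi^*D_*=\bR\,\varphi^*\sigma$ for every connected branched cover $\varphi$. For each $m$, all invertible operators sufficiently close to $D_*$ are $m$-elementary.
\end{Proposition}

\begin{proof}
We first find a nowhere vanishing $\sigma$ for which $\re\beta(\sigma,\sigma)$ is closed. Let $\mu$ be a Morse function on $\Sigma$ with one maximum, one minimum and $2g$ saddles. As a section of $K$, the form $\partial\mu$ has a zero of index $+1$ at each saddle and of index $-1$ at each extremum. Divide the critical points into two sets $Z_+$ and $Z_-$, each consisting of $g$ saddles and one extremum.

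Glue $K$ over $\Sigma\setminus Z_-$ to the trivial bundle over $\Sigma\setminus Z_+$ by identifying $\partial\mu$ with $1$. This gives a smooth line bundle with a section $\sigma_+$ vanishing exactly on $Z_+$. The bundle has degree $g-1$, so we may identify it smoothly with $L$. Then $\sigma_-=\partial\mu/\sigma_+$ is a smooth section of $K\otimes L^{-1}=L$ vanishing exactly on $Z_-$. Define $\sigma=(\sigma_1,\sigma_2)$ by $\sigma_1\pm i\sigma_2=\sigma_\pm$. It has no zeros, and
\[
\re\beta(\sigma,\sigma)=\re(\sigma_+\sigma_-)=\tfrac12\,d\mu .
\]

Choose a Euclidean metric on $N$ with $|\sigma|=1$. Define a real linear form $\ell$ on $N$ by $\ell(w)\,\vol=-\langle\delbar\sigma,w\rangle$. By \eqref{eq:stokes} we have $\ell(\sigma)=0$. Let $D_*$ be the operator with
\[
b_{D_*}(v,w)=(v,\sigma)\ell(w)-\ell(v)(w,\sigma)+(v,w)-(v,\sigma)(w,\sigma).
\]
Then $b_{D_*}(\sigma,w)=\ell(w)$, which says that $D_*\sigma=0$. Moreover $b_{D_*}(v,v)=|v|^2-(v,\sigma)^2$. By \eqref{eq:vanish}, any $s\in\ker\varphi^*D_*$ has the form $f\,\varphi^*\sigma$ with $f$ real-valued. The equation for $s$ becomes $\delbar f=0$, so $f$ is constant.

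Thus $D_*\in\clR_m(N)$ for all $m$. The segment from $D_*$ to $D_L\oplus D_L$ consists of definite operators, apart from its first point. The last assertion now follows from Lemma~\ref{lem:open}.
\end{proof}

\begin{remark}\label{rem:unique}
In each genus, any two of the operators $D_L\oplus D_L$ are joined, up to isomorphism, by a path of super-rigid operators. Indeed, all the data can be carried along a path of complex structures, so we may fix $j$. In the coordinates $v_\pm=v_1\pm iv_2$ we have $\beta(v,v)=v_+v_-$. So for another square root $L'$, a smooth isomorphism $L\to L'$ on the first coordinate and the induced isomorphism $K\otimes L^{-1}\to K\otimes L'^{-1}$ on the second preserve $\beta$. By \eqref{eq:stokes}, definiteness depends only on $\beta$, and the claim follows from convexity.
\end{remark}

\subsection{Proof of Theorem \ref{thm:components}}

Let $\clW$ be the set of operators with $1$-dimensional kernel. Near a point of $\clW$, Lyapunov--Schmidt reduction describes the non-invertible operators as the zero set of a smooth real function. Its derivative is nonzero by unique continuation. So $\clW$ divides a small neighbourhood of the point into two path connected halves, consisting of invertible operators of opposite signs.

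Let $\Omega$ be a path component of the set of invertible operators. If a point of $\clW$ lies in the closure $\overline\Omega$, then $\Omega$ contains one of the two halves there. Hence $\overline\Omega\cap\clW$ is open and closed in $\clW$. We will show that it contains $D_*$. Then $\Omega$ contains one of the two halves at $D_*$, and the theorem follows from Proposition~\ref{prop:star}.

\emph{Step 1: reaching the wall.} The operators whose kernel has dimension at least $2$, or contains a nonzero section with a zero, form a set of codimension at least $3$. This is \cite[Lemmas 5.3 and 5.4]{BS24}, and the proofs there keep $j$ fixed. Take a generic path from a point of $\Omega$ to an invertible operator of the opposite sign. Its first non-invertible point $D_1$ lies in $\overline\Omega\cap\clW$, and $\ker D_1$ is spanned by a nowhere vanishing section.

\emph{Step 2: moving the kernel.} Since $\dim(\Sigma\times[0,1])=3$ and $N$ has real rank $4$, this section can be joined to $\sigma$ by a path $\{\sigma_r\}_{r\in[0,1]}$ of nowhere vanishing sections. Choose $\bC$-linear endomorphisms $P_r$ of $N$ with $P_r\sigma_r=\dot\sigma_r$. Solve $\dot\gamma_r=P_r\gamma_r$ with $\gamma_0=\mathrm{id}$, so that $\gamma_r\sigma_0=\sigma_r$. Then $\gamma_rD_1\gamma_r^{-1}$ is a path in $\clW$ from $D_1$ to an operator $D_2$ with kernel $\bR\sigma$.

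\emph{Step 3: moving with fixed kernel.} Consider the paths
\[
D_{r,P}=(1-r)D_2+rD_*+r(1-r)P,\qquad r\in[0,1],
\]
where $P$ is an $\bR$-linear zeroth order term with $P\sigma=0$. All these operators kill $\sigma$. Such a path lies in $\clW$ unless there is a solution $(r,\xi)$ of
\begin{equation}\label{eq:extra}
D_{r,P}\,\xi=0,\qquad \xi\perp_{L^2}\sigma,\qquad\|\xi\|_{L^2}=1 .
\end{equation}
For fixed $P$, this is a Fredholm problem of index $1-2=-1$.

For $P=0$ the set of solutions is compact, and $0<r<1$ on it. Let $(r,\xi)$ be one of them. The sections $\xi$ and $\sigma$ are pointwise $\bR$-independent on some non-empty open set $U$. Otherwise $\xi=f\sigma$ with $f$ real and $\delbar f=0$, which contradicts \eqref{eq:extra}. So $P\xi$ can be any section with compact support in $U$. By unique continuation for the adjoint operator, such sections span $\coker D_{r,0}$.

By compactness, there is a finite dimensional space $V$ of terms $P$ for which \eqref{eq:extra} is transverse at all solutions with $P\in V$ small. These solutions $(P,r,\xi)$ form a manifold of dimension $\dim V-1$. By Sard's theorem, some small $P\in V$ admits no solution. Hence $D_2$ is joined to $D_*$ within $\clW$, and $D_*\in\overline\Omega$. \qed

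\section{Changing the normal operator of a curve}\label{sec:surgery}

\subsection{The local model}

\begin{Lemma}[Slow interpolation]\label{lem:slow}
Let $D,D'$ be invertible operators on $N$ with the same $j$ and the same sign. There is a smooth fibre-preserving map $a$, with $a(v)=0$ for $|v|\ge1$ and $a(v)=(D'-D)v$ for small $|v|$, such that the zero section is the only $J_{D,a}$-curve of degree $1$.
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:components}, there is a smooth path $\{D_r\}_{r\in\bR}$ of invertible operators with $D_r=D$ for $r\le0$ and $D_r=D'$ for $r\ge1$. There are constants $c_1,c_2$ such that
\[
|D_r-D_{r'}|\le c_1|r-r'|,\qquad\|\xi\|_{C^0}\le c_2\|D_r\xi\|_{C^0}
\]
for all $r,r'$ and all sections $\xi$. Fix $T>c_1c_2$. Put $r(v)=-T^{-1}\log|v|$ and $a(v)=(D_{r(v)}-D)v$, with $a(0)=0$.

Suppose that $Ds+a(s)=0$ and $R=\max|s|>0$. Put $\xi=s/R$ and $r_0=-T^{-1}\log R$. Where $s\ne0$, we have
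\[
|D_{r_0}\xi|=|(D_{r_0}-D_{r(s)})\xi|\le\frac{c_1}{T}\,|\xi|\,\bigl|\log|\xi|\bigr|\le\frac{c_1}{T}.
\]
Where $s=0$, we have $D_{r_0}\xi=D\xi=0$. Hence $1=\|\xi\|_{C^0}\le c_1c_2/T<1$, which is absurd.
\end{proof}

For $\lambda>0$ put $a_\lambda(v)=\lambda^{-1}a(\lambda v)$, so that $\Phi_\lambda^*J_{D,a}=J_{D,a_\lambda}$.

\begin{Lemma}[Implanting the model]\label{lem:implant}
Let $J\in\clJ(M)$, and let $C$ be an embedded $J$-curve in the interior of $M$ with normal operator $D$. Let $a$ be a smooth fibre-preserving map on $N_C$ with $a(v)=0$ for $|v|\ge1$ and $a(v)=(D'-D)v$ for small $|v|$. For small $\epsilon>0$ there are $J_\epsilon\in\clJ(M)$ with the following properties.
\begin{enumerate}[\normalfont(i)]
\item $J_\epsilon=J$ along $C$ and outside $\{|v|\le\epsilon\}$, and $\|J_\epsilon-J\|_{C^0}=O(\epsilon)$.
\item $\Phi_\delta^*J_\epsilon=J_{D,a_{\delta/\epsilon}}+O(\delta)$ on $\{|v|\le2\}$, uniformly in $\epsilon$.
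\item The normal operator of $C$ with respect to $J_\epsilon$ is $D'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $F$ be the bundle of $J$-antilinear endomorphisms of $TM$. In the compatible case, require them also to be symmetric. A $C^0$-small section $Y$ of $F$ gives an element
\[
J_Y=(1+\tfrac12JY)\,J\,(1+\tfrac12JY)^{-1}=J+Y+O(|Y|^2)
\]
of $\clJ(M)$. Taking the block $TC\to N_C$ defines a bundle map $F|_C\to\Lambda^{0,1}T^*C\otimes N_C$. It is onto, since in the compatible case we can add the transposed block. Choose a right inverse $\rho$, and identify $F$ over the tubular neighbourhood with the pullback of $F|_C$. Define
\[
Y_\epsilon(x,v)=\rho\bigl(2i\epsilon\,a(x,v/\epsilon)\bigr),\qquad J_\epsilon=J_{Y_\epsilon}.
\]
We have $|Y_\epsilon|\le c\min(|v|,\epsilon)$ with $c$ independent of $\epsilon$, and (i) follows.

At a point $(x,\delta v)$ with $|v|\le2$, the endomorphism $J_\epsilon-J$ is $O(\delta)$. Its block $TC\to N_C$ equals $2i\epsilon\,a(x,\delta v/\epsilon)+O(\delta^2)$. Pulling back by $\Phi_\delta$ and using \eqref{eq:rescale} gives (ii). Letting $\delta\to0$ with $\epsilon$ fixed gives (iii).
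\end{proof}

\subsection{The global modification}

\begin{Proposition}\label{prop:surgery}
Let $J\in\clJ^\Lambda(M)$ be $\Lambda$-rigid, and let $C_1,\dots,C_k$ be its curves of area at most $\Lambda$. Let $I\subset\{1,\dots,k\}$. For $i\in I$, let $D_i'$ be an invertible operator on $N_{C_i}$ with the same $j$ and the same sign as $D_{C_i}$. For $i\notin I$, put $D_i'=D_{C_i}$. Then arbitrarily $C^0$-close to $J$ there is a super-rigid $J'$ whose curves of area at most $\Lambda$ are the following.
\begin{enumerate}[\normalfont(i)]
\item For each $i$, one curve close to $C_i$, whose normal operator is as close to $D_i'$ as we wish.
\item Finitely many other curves, each of class $d[C_i]$ for some $i\in I$ and $d\ge2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose disjoint open tubular neighbourhoods $U_i$ of the $C_i$ in the interior of $M$. For each $i\in I$, apply Lemma~\ref{lem:slow} to $D_{C_i}$ and $D_i'$, and implant the result near $C_i$ by Lemma~\ref{lem:implant}. This gives a family $J_\epsilon$.

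We claim that for small $\epsilon$, every $J_\epsilon$-curve $S$ of area at most $\Lambda$ lies in some $U_i$, and equals $C_i$ unless $i\in I$ and $S$ has degree at least $2$ over $C_i$. Suppose that $S_n$ are counterexamples for a sequence $\epsilon_n\to0$. By Lemma~\ref{lem:compact}, a subsequence converges to $dC_i$ for some $i$ and some $d\le m(C_i)$. So $S_n\subset U_i$ has degree $d$ for large $n$. If $i\notin I$, then $J_{\epsilon_n}=J$ on $U_i$ and Lemma~\ref{lem:stable} gives $S_n=C_i$. Hence $i\in I$, $d=1$ and $S_n\ne C_i$.

Put $\delta_n=\max_{S_n}|v|$, and pass to a subsequence with $\delta_n/\epsilon_n\to\lambda\in[0,\infty]$. By Lemma~\ref{lem:implant}(ii), the structures $\Phi_{\delta_n}^*J_{\epsilon_n}$ converge uniformly on $\{|v|\le2\}$ to
\[
J_{D_i'}\ \text{ if }\lambda=0,\qquad \Phi_\lambda^*J_{D_{C_i},a}\ \text{ if }0<\lambda<\infty,\qquad J_{D_{C_i}}\ \text{ if }\lambda=\infty .
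\]
In each case the zero section is the only curve of degree $1$. This contradicts Lemma~\ref{lem:rescale} and proves the claim.

Fix such an $\epsilon$, and use (F1) to choose super-rigid $J_n'\to J_\epsilon$ in $C^\infty$. Each $C_i$ has the invertible normal operator $D_i'$ for $J_\epsilon$, so it persists as a $J_n'$-curve $C_{i,n}$. These are the curves in (i).

Let $S_n$ be any sequence of $J_n'$-curves of area at most $\Lambda$. By Lemma~\ref{lem:compact} and the claim, along a subsequence they lie in one $U_i$ with a fixed degree $d$. If $i\notin I$ or $d=1$, then the claim shows that they converge to $dC_i$. An invertible operator is $1$-rigid, so in both cases Lemma~\ref{lem:stable} gives $S_n=C_{i,n}$ for large $n$. Therefore $J'=J_n'$ has the required properties for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
By (F1) we may assume that $J$ is super-rigid. Call a curve $C$ of area at most $\Lambda$ \emph{bad} if $D_C$ is not $m(C)$-elementary. Let $\alpha(J)$ be the least area of a bad curve, or $\infty$ if there is none.

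Apply Proposition~\ref{prop:surgery} with $I$ indexing the bad curves. By Theorem~\ref{thm:components}, we may choose each $D_i'$ to be $m(C_i)$-elementary. By Lemma~\ref{lem:open}, we may arrange that none of the curves in part (i) of the proposition is bad. Hence $\alpha(J')\ge2\alpha(J)$. After finitely many repetitions, each as $C^0$-small as we like, we have $\alpha>\Lambda$, which means that no bad curve remains.
\end{proof}

\section{An extension of Taubes' Gromov invariant to all classes}\label{sec:invariant}

\subsection{Construction of the weights}

The series $G_h(q,t)$ has no constant term in $q$, and its coefficient of $q$ is $y^{2h-2}=t^{2h-2}+O(t^{2h})$. By induction on the divisibility of $A$ and then on $h$, the coefficients in an expansion $\sum x_{A,h}G_h(q^A,t)$ are unique. The same is true modulo classes of area greater than $\Lambda$, for the coefficients with $\omega(A)\le\Lambda$.

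\begin{Proposition}\label{prop:plain}
If $J\in\clJ^\Lambda(M)$ is $\Lambda$-elementary, then
\[
\GW(M,J)\equiv\sum_{\omega(A)\le\Lambda}\ \sum_h\Bigl(\sum_{C:\,A,h}\sgn(C)\Bigr)G_h(q^A,t).
\]
\end{Proposition}

\begin{proof}
If $D$ is $m$-elementary of genus $g$, then $E(D;q,t)=G_g(q,t)$ modulo $q^{m+1}$, by Lemma~\ref{lem:nu} and (F5). Substitute this into (F4).
\end{proof}

\begin{Proposition}[Properties of the weights]\label{prop:weights}
Let $D\in\clR_m(N)$ be invertible. Then $D$ has an $m$-filling. For $d\le m$ the integers $\w_{d,h}(D)$ are independent of all choices, and they satisfy
\begin{equation}\label{eq:expansion}
E(D;q,t)=\sum_{d\le m}\sum_h\w_{d,h}(D)\,G_h(q^d,t)\quad\text{modulo }q^{m+1}.
\end{equation}
Moreover, the following hold.
\begin{enumerate}[\normalfont(i)]
\item $\w_{d,h}(D)=0$ for $h<g$ and for all large $h$.
\item $\w_{1,g}(D)=1$, and $\w_{1,h}(D)=0$ for $h\ne g$.
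\item $\w_{d,h}(D)=0$ if $d\ge2$ and $D$ is $d$-elementary.
\item $\w_{d,h}$ extends to a locally constant function on $\clR_d(N)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
On the disc bundle $M$, the only $J_D$-curve of degree at most $m$ is the zero section. So $J_D\in\clJ^m(M)$ is $m$-rigid, and an $m$-filling $J$ exists by Theorem~\ref{thm:dense}. It is also a $d$-filling for every $d\le m$. By (F4) and (F2),
\[
\sgn(D)\,E(D;q,t)\equiv\GW(M,J_D)\equiv\GW(M,J).
\]
Proposition~\ref{prop:plain} now gives \eqref{eq:expansion} for the counts defined by $J$. The left side of \eqref{eq:expansion} involves no choices, so uniqueness of the expansion shows that the counts do not either.

Part (i) holds because a filling has finitely many curves of degree $d$, and each of them maps to $\Sigma$ with positive degree. If $D$ is $d$-elementary, then $J_D$ is itself a $d$-filling. This gives (iii). It also gives (ii), because every invertible operator is $1$-elementary by Theorem~\ref{thm:components}. Finally, \eqref{eq:expansion} and Lemma~\ref{lem:nu} give (iv).
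\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Formula \eqref{eq:Gr} makes sense for any $\Lambda$-rigid $J\in\clJ^\Lambda(M)$ and any class with $\omega(A)\le\Lambda$. Substitute \eqref{eq:expansion} into (F4), and use parts (i) and (ii) of Proposition~\ref{prop:weights}. We obtain
\begin{equation}\label{eq:global}
\GW(M,J)\equiv\sum_{\omega(A)\le\Lambda}\ \sum_h\Gr_{A,h}(M,\omega,J)\,G_h(q^A,t).
\end{equation}
By (F2) and uniqueness of the expansion, $\Gr_{A,h}(M,\omega,J)$ depends only on the path component of $J$ in $\clJ^\Lambda(M)$.

Now take $M=X$. A super-rigid $J$ is $\Lambda$-rigid for every $\Lambda$, so comparing \eqref{eq:global} with \eqref{eq:IP} gives $\Gr_{A,h}(X,\omega,J)=e_{A,h}(X)$. Part (ii) follows from Theorem~\ref{thm:dense} and Proposition~\ref{prop:plain}. A $\Lambda$-elementary structure has finitely many curves of class $A$, so $\Gr_{A,h}(X,\omega)=0$ for large $h$. \qed

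\begin{remark}[Other symplectic $6$-manifolds]\label{rem:general}
Theorem~\ref{thm:main} holds on every closed symplectic $6$-manifold for classes with $c_1(A)=0$. One considers only curves with $c_1\le0$, and adds to the definitions of super-rigid and $\Lambda$-rigid the requirement that none of the curves concerned has $c_1<0$. Generic $J$ satisfy this. For such a $J$, every component of a limit cycle or stable map of total Chern number at most $0$ has $c_1=0$. The structures $J_\epsilon$ in Proposition~\ref{prop:surgery} also satisfy the requirement, because their curves lie in the $U_i$. The proofs are otherwise unchanged.
\end{remark}

\subsection{Wall crossing and universality}

\begin{Corollary}[Wall crossing]\label{cor:wall}
Let $D,D'\in\clR_d(N)$ be invertible, with the same $j$ and the same sign. Let $J'$ be obtained from $J_D$ by applying Proposition~\ref{prop:surgery} to the zero section, with $\Lambda=d$ and new operator $D'$. Then
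\[
\w_{d,h}(D)-\w_{d,h}(D')=\sgn(D)\sum_{\substack{k\mid d\\k\ge2}}\ \sum_{\deg S=k}\sgn(S)\,\w_{d/k,h}(D_S),
\]
where $S$ runs over the $J'$-curves in the disc bundle.
\end{Corollary}

\begin{proof}
By \eqref{eq:global}, the structures $J_D$ and $J'$ have the same weighted count in degree $d$. The only $J'$-curve of degree $1$ has the sign and weights of $D'$, by Proposition~\ref{prop:weights}(iv).
\end{proof}

Taking $D'$ elementary computes the weights by a finite recursion on the degree. For prime $d$, the right side is simply a signed number of curves.

\begin{Corollary}[Universality]\label{cor:universal}
For all $d\ge1$ and in every genus, let $u_d$ be a locally constant function on $\clR_d(N)$ with values in an abelian group, invariant under isomorphisms of operators. Let $\kappa_{d,g}$ be its value at $D_L\oplus D_L$ in genus $g$. Suppose that
\[
\sum_{dB=A}\ \sum_g\ \sum_{C:\,B,g}\sgn(C)\,u_d(D_C)
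\]
is the same for all super-rigid $J$ on $X$. Then it equals $\sum_{dB=A}\sum_g\Gr_{B,g}(X,\omega)\,\kappa_{d,g}$.
\end{Corollary}

\begin{proof}
By Remark~\ref{rem:unique}, $\kappa_{d,g}$ is well defined and is the value of $u_d$ on every $d$-elementary operator of genus $g$. Evaluate the sum at a super-rigid $\omega(A)$-elementary $J$ and use Theorem~\ref{thm:main}(ii).
\end{proof}

\section{Application to the conjecture of Bai and Swaminathan}\label{sec:BS}

\subsection{Comparison of the weights}

The weight $\w^{\BS}_{2,h}(D)$ is defined in \cite[\S5.1]{BS24} for $D\in\clR_2(N)$. One joins $D$ by a generic path to an invertible $\bC$-linear operator in $\clR_2(N)$. One then counts, with signs, the smooth double covers of genus $h$ on which some operator of the path has anti-invariant kernel. A path inside $\clR_2(N)$ contributes nothing. So $\w^{\BS}_{2,h}$ is locally constant on $\clR_2(N)$, and it vanishes on invertible $\bC$-linear operators. Besides these two facts, we use only the invariance theorem \cite[Theorem 1.6]{BS24}.

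\begin{Lemma}\label{lem:const}
The difference $\Delta_h=\w_{2,h}-\w^{\BS}_{2,h}$ is constant on $\clR_2(N)$.
\end{Lemma}

\begin{proof}
The function $\Delta_h$ is locally constant. For every $g$ there is a projective K3 surface containing a smooth curve $C$ of genus $g$ in a primitive class $A$. Let $X$ be its product with an elliptic curve. By Theorem~\ref{thm:main} and \cite[Theorem 1.6]{BS24}, the sum
\begin{equation}\label{eq:diff}
\sum_{[S]=A}\sgn(S)\,\Delta_h(D_S)=\Gr_{2A,h}(X,\omega)-\Gr^{\BS}_{2A,h}(X,\omega)
\end{equation}
over $J$-curves of class $A$ is the same for all super-rigid $J$.

Let $D,D'\in\clR_2(N)$ be invertible, with the same $j$ and the same sign. Choose a compatible $J$ which makes $C$ holomorphic and induces $j$ on it. By Lemma~\ref{lem:implant}, we may arrange that $D_C=D$. Perturb $J$ to a super-rigid structure. This moves $C$, $j$ and $D$ slightly, and we move $D'$ slightly so that it has the new $j$. Neither $\Delta_h(D)$ nor $\Delta_h(D')$ changes.

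Now apply Proposition~\ref{prop:surgery} to this one curve, with $\Lambda=\omega(A)$ and new operator $D'$. No curve of class $A$ is created, and the operators of the other curves of class $A$ move arbitrarily little. So \eqref{eq:diff} gives $\Delta_h(D)=\Delta_h(D')$.

Both signs occur arbitrarily close to $D_*\in\clR_2(N)$, and invertible operators are dense. Hence $\Delta_h$ is constant for fixed $j$. It is then constant on $\clR_2(N)$, because it is locally constant and the space of complex structures is connected.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BS}}

Invertible $\bC$-linear operators in $\clR_2(N)$ exist by \cite{BP06} or \cite[Lemma 5.15]{BS24}. Let $D$ be one of them, so that $\Delta_h=\w_{2,h}(D)$. Comparing coefficients of $q^2$ in \eqref{eq:expansion} gives
\begin{equation}\label{eq:q2}
\sum_h\Delta_h\,y^{2h-2}=[q^2]\bigl(E(D;q,t)-G_g(q,t)\bigr).
\end{equation}

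For this $D$, the bundle in (F3) is the holomorphic bundle with fibres $H^1(\varphi^*N)$. The algebraic and symplectic virtual classes agree \cite{LT99}, so the numbers $\nu_{d,h}(D)$ for $d\le2$ are the non-equivariant local invariants of Bryan and Pandharipande (see \cite[\S2]{BP06}). Their disconnected series in degree $2$ is \cite[\S8]{BP08}
\[
[q^2]\exp E(D;q,t)=y^{4g-4}\bigl((4-2y)^{g-1}+(4+2y)^{g-1}\bigr).
\]
On the other hand, both partitions of $2$ have hook lengths $2$ and $1$, and $(2\sin t)^2=y^2(4-y^2)$. Hence
\[
[q^2]\exp G_g(q,t)=2y^{4g-4}(4-y^2)^{g-1}.
\]
The series $E(D;q,t)$ and $G_g(q,t)$ have the same coefficient of $q$. So the right side of \eqref{eq:q2} is the difference of the last two displays, which is \eqref{eq:c}. This proves that $\Delta_h=c_{g,h}$.

The series \eqref{eq:c} vanishes for $g=0$ and $g=1$. For $g\ge2$ it is a polynomial with lowest term $g(g-1)4^{g-2}\,y^{4g-2}$. That is,
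\begin{equation}\label{eq:lowest}
c_{g,h}=0\ \text{ for }h<2g,\qquad c_{g,2g}=g(g-1)4^{g-2}.
\end{equation}
Now let $X$ be arbitrary and $A$ primitive. Then $\sum_{C:\,A,g}\sgn(C)=e_{A,g}=n_{A,g}$, so \eqref{eq:diff} becomes \eqref{eq:BS}.

By \eqref{eq:lowest}, the correction in \eqref{eq:BS} vanishes for $h\le3$. If $g\ge2$ is minimal with $n_{A,g}\ne0$, then it is nonzero for $h=2g$. In particular,
\[
\Gr^{\BS}_{2A,4}=e_{2A,4}-2\,n_{A,2}.
\]
The following example completes the proof. \qed

\begin{Example}
Let $\pi:X\to S=\bP^1\times\bP^1$ be a smooth Calabi--Yau Weierstrass fibration. Identify $S$ with the zero section, whose normal bundle is $K_S$. Let $A$ be the class of a curve of bidegree $(2,3)$ in $S$. It is primitive because $\pi_*A$ is.

The divisor $S-\pi^*K_S$ has degree zero on the curves in $S$, and positive degree on all other irreducible curves. So every stable map of class $A$ has image in $S$, and $n_{A,g}(X)$ is the corresponding invariant of local $\bP^1\times\bP^1$. In genus $2$ and bidegree $(2,3)$ this invariant equals $-12$. The value is computed in \cite{AMV04}, by a formula proved in \cite{LLLZ09}. Therefore
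\[
\Gr^{\BS}_{2A,4}(X,\omega)=e_{2A,4}(X)+24 .
\]
\end{Example}

\end{document}
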